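\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\setlist[enumerate,1]{label=\roman*., leftmargin=8mm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\St}{\mathcal S}
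\newcommand{\Ms}{\mathfrak M}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\rr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\lpc}{\Delta}
\newcommand{\mb}{\mathbf}
\newcommand{\bs}{\boldsymbol}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Nonlinear instability of linearly stable liquid Lane--Emden stars\\ under irrotational perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A liquid Lane--Emden star is a spherical equilibrium of the free boundary Euler--Poisson system with pressure $p=\rho^\gamma-1$. Lam showed that such a star, if linearly stable under radial perturbations, is linearly stable under all irrotational ones. We prove that for the nonlinear system this stability fails in the smooth topology, for every one of these stars and every $\gamma\in[1,2]$. There is an absolute constant $k_0$ such that, for any $k$ and $M$, one can find irrotational data arbitrarily close to the star in $C^k$ whose evolution either breaks down or exceeds $M$ in $C^{k_0}$. For a residual set of central densities the perturbations can be taken to preserve the mass, and those of size $\eps$ act within time $\eps^{-1-o(1)}$. The instability is a cascade of energy to short wavelengths: a small surface wave locks in phase with the sound travelling along one diameter of the star and raises its frequency exponentially in time.
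\end{abstract}

\section{Introduction}

\subsection{The Euler--Poisson system}

A self-gravitating liquid with density $\rho$ and velocity $\mb u$, occupying a bounded domain $\Omega(t)\subset\R^3$, obeys
\begin{equation}\label{EP}
\partial_t\rho+\grad\cdot(\rho\mb u)=0,\qquad \rho D_t\mb u+\grad p+\rho\grad\Phi=\mb 0,\qquad
\Phi(t,\mb x)=-\int_{\Omega(t)}\frac{\rho(t,\mb y)}{|\mb x-\mb y|}\dd\mb y,
\end{equation}
where $D_t=\partial_t+\mb u\cdot\grad$ and $p=\rho^\gamma-1$ with $\gamma\in[1,2]$. The surface $\partial\Omega(t)$ moves with the fluid, and $p=0$ on it. By a \emph{$C^k$ solution} we mean one whose surface sweeps out a $C^k$ hypersurface of space-time, with $\rho$ and $\mb u$ of class $C^k$ up to this hypersurface.

The enthalpy $h$ and the sound speed $c$ are
\[
h=\int_1^\rho\gamma s^{\gamma-2}\dd s,\qquad c^2=\gamma\rho^{\gamma-1}=\gamma+(\gamma-1)h.
\]
A flow that is initially irrotational remains so. With $\mb u=\grad\phi$, the system becomes
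\begin{equation}\label{pot}
D_th+c^2\lpc\phi=0,\qquad \partial_t\phi+\tfrac12|\grad\phi|^2+h+\Phi=0\quad\text{in }\Omega(t),\qquad h=0\quad\text{on }\partial\Omega(t).
\end{equation}
The potential $\phi$, and the equation for it, are understood modulo functions of $t$.

\subsection{Lane--Emden stars}

For $\kappa>1$, let $\bar\rho$ be the radial solution of $\lpc\bar h+4\pi\bar\rho=0$ with $\bar\rho(0)=\kappa$. It decreases and reaches the value $1$ at a finite radius $R$. Its restriction to $B_R$, with $\mb u=\mb 0$, is the liquid Lane--Emden star of central density $\kappa$; see \cite{Lam24}. Its surface gravity, and the time sound takes to cross it, are
\[
g=-\bar h'(R)>0,\qquad \tau=2\int_0^R\frac{\mathrm dr}{\bar c(r)}.
\]

\begin{lemma}\label{nonconst}
The function $\kappa\mapsto\tau\sqrt{g/R}$ is not constant on any interval.
\end{lemma}
\begin{proof}
By scaling, $\bar\rho(r)=\kappa\rho_*(\kappa^{1-\gamma/2}r)$, where $\rho_*$ is real analytic and $\rho_*'<0$ for $r>0$. So the function is positive and real analytic on $(1,\infty)$. Since $4\pi r/3\le-\bar h'(r)\le4\pi\kappa r/3$, we have $R\to0$ and $g/R\to4\pi/3$ as $\kappa\to1$. As $\tau\le2R/\sqrt\gamma$, the function tends to $0$ in this limit.
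\end{proof}

\subsection{History and Background}

The linear theory of liquid stars is due to Lam. They are radially stable if $\gamma\ge4/3$ or $\kappa$ is close to $1$, and unstable if $\gamma<4/3$ and $\kappa$ is large \cite{Lam24}. The number of growing modes changes only at critical points of the mass \cite{LamTP}. In \cite{Lam26}, the starting point of this paper, he removed the symmetry assumption: for radially stable stars the linearised energy is coercive on irrotational perturbations orthogonal to the translations. He also found that this energy does not control the gradient of the displacement, because of surface modes of high degree, and suggested that the stability might therefore be weak. The corresponding linear theory for gaseous stars is in \cite{JM,LZ}.

Nonlinear instability is known for stars with a growing mode, by Jang \cite{Jang} for gases and by Hao and Miao \cite{HM} for liquids. For linearly stable gaseous stars, Rein \cite{Rein} and Lin, Wang and Zhu \cite{LWZ} proved stability in an energy distance, assuming in the non-symmetric case that a global solution exists. Such results do not say whether a small smooth perturbation stays smooth and small. In that direction, Bieri, Miao, Shahshahani and Wu \cite{BMSW} showed that irrotational perturbations of size $\eps$ of a two-dimensional incompressible self-gravitating disc stay of size $\eps$ for a time of order $\eps^{-2}$.

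We show that for liquid stars the answer is negative, and that the surface modes singled out in \cite{Lam26} are the cause. The result belongs with those on growth of Sobolev norms near a stable equilibrium. The model is the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} for the cubic Schr\"odinger equation, where the data are small in the norm that later grows. For free surface flows, the closest result we know is that of Langella, Maspero, Murgante and Terracina \cite{LMMT} on incompressible water waves with constant vorticity. Here the flow has no vorticity, and the data are small in an arbitrarily strong norm while the growth takes place in a fixed one.

The underlying mechanism is Fermi acceleration. For linear waves and a \emph{prescribed} periodic motion of the boundary, exponential growth along a resonant ray is classical; see Popov and Rangelov \cite{PR}, Cooper \cite{Cooper}, and de la Llave and Petrov \cite{LP}. The same effect has been discussed for test fields around oscillating stars \cite{ICZ}. In our problem the boundary is an unknown of a quasilinear Hamiltonian system, so the driving motion has to be supplied, and sustained, by the solution itself.

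\subsection{Notations}

We write $\mb x=(x',x_3)$ and $r=|\mb x|$, and $\mb n$ is the outward unit normal. A function has \emph{degree $l$} if it is a sum of radial functions times spherical harmonics of degree $l$. It is \emph{even} if it is invariant under $\mb x\mapsto-\mb x$. We denote by $\G$ the finite group generated by $\mb x\mapsto-\mb x$ and the rotation by $2\pi/3$ about the $x_3$-axis. For a symmetric operator or form $\A$, we write $\A[\psi]$ for its quadratic form. Complex interpolation spaces are denoted by $[\cdot,\cdot]_s$.

\section{Formulation and results}

\subsection{Perturbation of liquid Lane--Emden stars}

We describe an irrotational state near the star by a triple $U=(\zeta,q,\varphi)$ in
\[
\Y^m=H^{m+1/2}(\partial B_R)\times H^m(B_R)\times\big(H^{m+1}(B_R)/\R\big),\qquad m\ge4,
\]
with a rotation invariant Hilbert norm $\|\cdot\|_m$. If $\tilde\zeta$ is the harmonic extension of $\zeta$, the state is given by
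\[
X(\mb y)=\big(1+\tilde\zeta(\mb y)/R\big)\mb y,\qquad\Omega=X(B_R),\qquad h\circ X=\bar h+q,\qquad\phi\circ X=\varphi.
\]
Let $\tr U=q|_{\partial B_R}$, and let $\Ms(U)$ be the total mass. The system \eqref{pot} reads
\begin{equation}\label{FU}
\partial_tU=F(U),\qquad\tr U=0,
\end{equation}
where the components of $F$ are
\begin{gather*}
\partial_t\zeta=\frac{\mb n\cdot\grad\phi}{\mb n\cdot\mb e_r}\circ X,\qquad
\partial_tq=(\partial_tX-\grad\phi\circ X)\cdot(\grad h\circ X)-(c^2\lpc\phi)\circ X,\\
\partial_t\varphi=\partial_tX\cdot(\grad\phi\circ X)-\big(\tfrac12|\grad\phi|^2+h+\Phi\big)\circ X.
\end{gather*}
The map $F$ commutes with rotations and reflections, and it is smooth from a neighbourhood of $0$ in $\Y^m$ to $\Y^{m-1}$. For the local terms this is the algebra property of Sobolev spaces. For $\Phi\circ X$, extend $X$ to a diffeomorphism of $\R^3$ and solve the pulled-back Poisson equation by a Neumann series, in functions of class $H^{m+1}$ on either side of $\partial B_R$.

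The formal time derivatives of $U$ are $F_0(U)=U$ and $F_{j+1}(U)=DF_j(U)F(U)$.

\begin{definition}
A state $U\in\Y^{3k}$ is \emph{admissible of order $k$} if $\tr F_j(U)=0$ for $0\le j\le k$.
\end{definition}

These are the usual compatibility conditions $D_t^jh=0$ on $\partial\Omega$.

\subsection{The linearised system}

Let $U(t)$ be a solution and $W=(\delta\zeta,\delta q,\delta\varphi)$ a variation of it. Put $\mb d=\delta X\circ X^{-1}$. We use Alinhac's good unknowns \cite{Ali}, that is, the variations at a fixed point of space:
\[
\xi=\mb d\cdot\mb n,\qquad \hh=\delta q\circ X^{-1}-\mb d\cdot\grad h,\qquad\varrho=\rho c^{-2}\hh,\qquad\psi=\delta\varphi\circ X^{-1}-\mb d\cdot\grad\phi.
\]
Then $\mu=\varrho\dd\mb x+\xi\dd S$ is the variation of the measure $\rho\mb 1_\Omega\dd\mb x$. We write $w=(\mu,\psi)$. The condition $\tr W=0$ becomes
\begin{equation}\label{constraint}
\hh=a\xi\quad\text{on }\partial\Omega,\qquad\text{where }a=-\partial_{\mb n}h.
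\end{equation}

Let $H=L^2(\Omega)\times L^2(\partial\Omega)$, and embed $V=H^1(\Omega)$ in $H$ by $\psi\mapsto(\psi,\psi|_{\partial\Omega})$. We regard $\mu=(\varrho,\xi)$ as an element of $H$, with pairing $\langle\mu,\psi\rangle=\int\psi\dd\mu$. Define
\[
\A[\psi]=\int_\Omega\rho|\grad\psi|^2,\qquad
\B=\B^{\loc}+\K,\qquad\B^{\loc}\mu=(c^2\varrho/\rho,\ a\xi),\qquad\K\mu=-\int\frac{\mathrm d\mu(\mb y)}{|\cdot-\mb y|}.
\]
The operator $\K$ is bounded from $V^*$ to $V$, and \eqref{constraint} gives $\B\mu\in V$. We transport functions and measures to $B_R$ by the flow map $\bs\eta(t)$ of $\mb u$, with $\bs\eta(0)=X(0)$. The spaces and the pairing are then fixed, while $\A$ and $\B$ depend on $t$.

\begin{lemma}[Linearised Euler--Poisson system]\label{lin}
Let $U(t)$ solve \eqref{FU}, let $\tilde U(t)$ be a curve with $\tr\tilde U=0$, and suppose both are small in $\Y^{20}$. For $W=\tilde U-U$ we have, modulo constants in the second equation,
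\begin{equation}\label{AB}
\dot\mu=\A(t)\psi+f_1,\qquad\dot\psi=-\B(t)\mu+f_2.
\end{equation}
Here $f_1\in H$ and $f_2\in V$, and on $\Omega(t)$ their components are bounded in $C^1$ by a constant times $\|\partial_t\tilde U-F(\tilde U)\|_{19}+\|W\|_{20}^2$.
\end{lemma}
\begin{proof}
By Taylor's formula, $\partial_tW-DF(U)W$ obeys this bound in $\Y^{19}$. Let $(f_1,f_2)$ be its good unknowns. The continuity equation and the motion of the surface together say that $\frac{\mathrm d}{\mathrm dt}\int_\Omega\rho\chi=\int_\Omega\rho(\partial_t\chi+\grad\phi\cdot\grad\chi)$ for every smooth $\chi(t,\mb x)$. Linearising this identity and Bernoulli's equation at the solution $U$ gives
\[
\frac{\mathrm d}{\mathrm dt}\langle\mu,\chi\rangle=\langle\mu,D_t\chi\rangle+\int_\Omega\rho\grad\psi\cdot\grad\chi+\langle f_1,\chi\rangle,\qquad D_t\psi+\hh+\K\mu=f_2.
\]
After transport, the first equation is the first one in \eqref{AB}. The second equation and its trace, rewritten by \eqref{constraint}, give the other one.
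\end{proof}

We write $\A_0,\B_0$ for the operators at $U=0$, where $a=g$. There \eqref{AB} is a separable Hamiltonian system in the sense of \cite{LZ}.

\begin{definition}
Let $\St$ be the set of $\kappa>1$ for which $\B_0$ is coercive on the radial $\mu\in H$ with $\langle\mu,1\rangle=0$. We call these stars \emph{linearly stable}.
\end{definition}

The set $\St$ is open. For a displacement $\bs\theta$ with $\grad\cdot\bs\theta=0$ on $\partial B_R$, the quadratic form $\langle\mb L\bs\theta,\bs\theta\rangle_{\bar\rho}$ of \cite{Lam26} equals $\B_0[\mu]$ with $\mu=(-\grad\cdot(\bar\rho\bs\theta),\bs\theta\cdot\mb e_r)$. The $\mu$ coming from radial $\bs\theta$ are dense among radial elements of zero mass. The main theorem of \cite{Lam26} bounds this form below by a multiple of $\|\mu\|_H^2$, for $\bs\theta$ orthogonal to the translations, when $\gamma\ge4/3$ or $\kappa$ is close to $1$. Hence $\St=(1,\infty)$ if $\gamma\ge4/3$, and $\St$ contains an interval $(1,\kappa_*)$ for every $\gamma$.

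\subsection{Main results}

\begin{theorem}[Nonlinear instability]\label{main}
There is an absolute integer $k_0$ with the following property. Let $\gamma\in[1,2]$, $k\ge k_0$, $M>0$ and $\delta\in(0,1)$. For every $\kappa$ in an open dense subset of $\St$, there are $\eps_0\in(0,\delta)$ and a $\G$-invariant irrotational state $U_0$, admissible of order $k$, with
\[
\Ms(U_0)=\Ms(0),\qquad\|U_0\|_{3k}\le\eps_0,
\]
such that the following hold.
\begin{enumerate}
\item No $C^{k_0}$ solution of \eqref{EP} with data $U_0$ exists on $[0,\eps_0^{-1-\delta}]$ and satisfies
\begin{equation}\label{bound}
\sup_t\Big(\|\rho(t)\|_{C^{k_0}(\overline{\Omega(t)})}+\|\mb u(t)\|_{C^{k_0}(\overline{\Omega(t)})}\Big)\le M.
\end{equation}
\item A $C^{k_0}$ solution with data $U_0$ that satisfies \eqref{bound} on a shorter interval $[0,T']$ obeys $\|U(t)\|_{20}\le\eps_0$ on that interval.
\end{enumerate}
\end{theorem}

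\begin{corollary}[Every linearly stable star is unstable]\label{every}
Let $\kappa>1$ lie in the closure of $\St$. For all $k\ge k_0$, $M$ and $\delta>0$ there are irrotational data $U_0$, admissible of order $k$, with $\|U_0\|_{3k}<\delta$, that have no global $C^{k_0}$ solution satisfying \eqref{bound}. For $\gamma\ge4/3$ this applies to every liquid Lane--Emden star.
\end{corollary}
\begin{proof}
After rescaling $B_R$ to the unit ball, the star depends continuously on $\kappa$ in every $\Y^m$. Apply Theorem \ref{main} to a nearby central density.
\end{proof}

\begin{corollary}[Perturbations of fixed mass]\label{generic}
For a residual set of $\kappa\in\St$, the conclusion of Theorem \ref{main} holds for all $k\ge k_0$, $M$ and $\delta$.
\end{corollary}
\begin{proof}
Intersect the open dense sets given by $k=M=n$ and $\delta=1/n$, for $n\ge k_0$.
\end{proof}

\begin{remark}
The data have zero momentum and no vorticity, so the instability is unrelated to the kernel of the linearised operator found in \cite{Lam26}. By ii., the low norms stay small until \eqref{bound} fails or the solution ceases to be $C^{k_0}$. In particular the surface stays nearly spherical and the Taylor sign condition persists up to that time. Corollary \ref{generic} shows that there is no general stability theorem on the time scale $\eps^{-2}$ of \cite{BMSW}, even with a loss of derivatives.
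\end{remark}

\begin{remark}
Theorem \ref{main} is an alternative between growth and breakdown, and we do not prove that a singularity forms. We neither use nor prove local existence. For that question see \cite{Lind,LuoZ}, and, with self-gravity, \cite{GLL}, where the existence theorem assumes a large sound speed. The constant $k_0$ is large and we have not optimised it. In Corollary \ref{every} the perturbation may change the mass slightly. We do not know whether this can be avoided outside the residual set.
\end{remark}

\section{Proof of Theorem \ref{main}}

The perturbation has two parts. The \emph{pump} is a surface mode of large degree $l$ and amplitude $\eps$. Its frequency $\omega$ is of order $\sqrt l$, so a small change of $\kappa$ brings $\omega\tau$ close to $2\pi\mathbb Z$. Sound travelling along the axis then meets the surface at the same phase on every pass, and by time $1/\eps$ its frequency has been multiplied by at least $e^{c_0\sqrt l}$. The \emph{seed} is a much smaller sound pulse placed on this ray.

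There are three obstacles. First, a standing surface wave can lose its energy to sound of twice its frequency, as in Longuet-Higgins' theory of microseisms \cite{LH}. We prevent this by superposing three waves that travel along different great circles. Second, the pulse must stay focused during $1/\eps$ reflections. We choose the phase of the pump so that the two poles form a stable resonator, in the sense of laser optics \cite{KL}. Third, the direct energy estimate allows errors to grow much faster than the pulse. We replace the energy by the wave action, which lies half a derivative lower, and prove that it is almost conserved. This is the main analytic step.

\medskip\noindent\textbf{Conventions.} Fix $\gamma,k,M,\delta$ and a compact interval $I\subset\St$ with non-empty interior. It suffices to prove the conclusion on a non-empty open subset of $I$. All estimates are uniform in $\kappa\in I$. Let $l$ be even, and put
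\[
\eps=l^{-N},\qquad T=1/\eps,\qquad\eps_0=\eps^{1/(1+\delta)}.
\]
We write $x\lesssim y$, or $x=\OO(y)$, if $|x|\le l^Cy$ for all large $l$, with an exponent $C$ that depends only on $k$. We take $N$ so large that the finitely many factors $l^C$ that occur are at most $\eps^{-\delta/1000}$. An exponent $K\ge2$, depending only on $k$, will be fixed later. The degree $l$ is chosen last, large in terms of everything else. The symbol $O(\cdot)$ has its usual meaning, and $c_0$ denotes positive constants independent of $l$.

\subsection{Surface modes}

\begin{lemma}\label{modes}
The form $\B_0$ is coercive on the even $\mu$ of zero mass. On even functions modulo constants, $\B_0\A_0$ is therefore positive and self-adjoint for the inner product $\B_0^{-1}$, with compact resolvent. Call the square roots of its eigenvalues frequencies. For large $l$ the following hold.
\begin{enumerate}
\item The lowest frequency $\omega_l$ of degree $l$ satisfies $\omega_l^2=gl/R+O(1)$. It has a single radial profile, and all other frequencies of degree $l$ are at least $c_0l$.
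\item If $\omega',\omega''$ are frequencies of degrees $l',l''$ with $l'+l''\ge l$, then $\omega'+\omega''\ge\omega_l+c_0$.
\item For each spherical harmonic $Y$ of degree $l$, the corresponding solution $e^{-i\omega_lt}(\mu,\psi)$ of the linearised system can be normalised by $\xi=Y$. Then $\psi=f_\psi(r)Y$ and $\hh=f_h(r)Y$, where
\[
|f_\psi(R)|+\int_0^R\big(\omega_l|f_\psi|+|f_h|\big)\dd r=O(l^{-1/2}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We start with the classical Antonov--Lebovitz argument. In degree $l$, the operator $-\K$ acts on radial profiles by the positive kernel $\frac{4\pi}{2l+1}\min(r,s)^l/\max(r,s)^{l+1}$. For $l\ge1$ this is at most $3/(2l+1)$ times the kernel of degree one. Translations give a null vector of $\B_0$ of degree one, with the positive profile $(-\bar\rho',1)$. Schur's test with this profile yields
\[
\Big(1-\frac3{2l+1}\Big)\B_0^{\loc}\le\B_0\le\B_0^{\loc}\qquad\text{in degree }l\ge2.
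\]
Together with $\kappa\in\St$ this proves coercivity. The resolvent is compact because $V\subset H$ is compact.

i. The eigenvalues are the min-max values of $\A_0[\psi]/\B_0^{-1}[\psi]$, and
\[
\B_0^{-1}[\psi]=\big(1+O(l^{-1})\big)\Big(\int_{B_R}\bar\rho\bar c^{-2}\psi^2+g^{-1}\int_{\partial B_R}\psi^2\Big).
\]
In degree $l$ we have $\bar\rho\ge1$ and
\begin{equation}\label{hardy}
\int_{B_R}|\grad\psi|^2\ge\frac lR\int_{\partial B_R}\psi^2,\qquad\int_{B_R}|\grad\psi|^2\ge l^2\int_{B_R}\frac{\psi^2}{r^2}.
\end{equation}
This gives the lower bound for $\omega_l^2$, and the test function $r^lY$ gives the upper bound. On profiles vanishing at $R$, which form a subspace of codimension one, the quotient is at least $c_0l^2$.

ii. By i., $\omega'^2+\omega''^2\ge\omega_l^2-O(1)$. One of the two degrees is at least $l/2$, so $\omega'\omega''\ge c_0\sqrt l$. Hence $(\omega'+\omega'')^2\ge\omega_l^2+c_0\sqrt l$, which gives the claim.

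iii. Take $\|Y\|_{L^2}=1$. For a mode, $\A_0[\psi]=\B_0[\mu]=O(\|\mu\|_H^2)$, and also $\|\K\mu\|_V=O(\|\mu\|_H)$. By \eqref{hardy}, the profiles of $\psi$ and $\K\mu$ are $O(l^{-1}\|\mu\|_H)$ in $L^2(\mathrm dr)$, and $f_\psi(R)=O(l^{-1/2}\|\mu\|_H)$. Since $\hh=i\omega_l\psi-\K\mu$, we get $\|f_h\|_{L^2(\mathrm dr)}=O(l^{-1/2}\|\mu\|_H)$. Thus $\|\mu\|_H=O(\|\xi\|_{L^2})$, and the claim follows.
\end{proof}

Write $\omega=\omega_l$. It is continuous in $\kappa$, and $\omega\tau=\sqrt l\,\tau\sqrt{g/R}+O(l^{-1/2})$. By Lemma \ref{nonconst}, for large $l$ the range of $\omega\tau-\eps\omega/\sqrt\gamma$ on $I$ has length greater than $2\pi$. So there is a non-empty open set of $\kappa\in I$ for which
\begin{equation}\label{res}
\frac12<\sqrt\gamma\,\frac{\omega\tau-2\pi n_0}{\eps\omega}<\frac32\qquad\text{for some integer }n_0.
\end{equation}
From now on $\kappa$ lies in this set.

\subsection{The pump}

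Let $\mb v_1,\mb v_2,\mb v_3$ be unit vectors orthogonal to $\mb e_3$ that make angles $2\pi/3$ with one another. On the unit sphere put
\[
Y=\tfrac13(Y_1+Y_2+Y_3),\qquad Y_j=(x_3+i\mb v_j\cdot\mb x)^l.
\]
This is a $\G$-invariant spherical harmonic of degree $l$ with $Y(\pm\mb e_3)=1$. Let $E=E[Y]$ be the mode of Lemma \ref{modes}, written in the variables $(\zeta,q,\varphi)$, and let $\psi_E,\hh_E$ be its Eulerian components. Expand $F(U)=\LL U+\Q(U,U)+O(\|U\|^3)$. Then $\LL E=-i\omega E$ and $\tr E=0$.

\begin{lemma}[Approximate solution]\label{pump}
There are $\G$-invariant $E_0,E_2$ with $\tr E_0=\tr E_2=0$ and $\|E\|_{3k}+\|E_0\|_{3k}+\|E_2\|_{3k}\lesssim1$ such that
\[
U_a=\eps\Re(e^{-i\omega t}E)+\eps^2\Re(e^{-2i\omega t}E_2+E_0)
\]
satisfies $\|\partial_tU_a-F(U_a)\|_{20}+|\Ms(U_a)-\Ms(0)|\lesssim\eps^3$ for all $t$.
\end{lemma}
\begin{proof}
We need to solve, up to errors $\OO(\eps)$,
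\[
(-2i\omega-\LL)E_2=\tfrac12\Q(E,E),\qquad-\LL E_0=\tfrac12\Q(E,\bar E).
\]
By rotation invariance the right-hand sides involve only degrees at most $2l$. In good unknowns, each of these equations and the one for $E$ consists of a Neumann problem for $\psi$, whose boundary data have degree at most $2l$, and a formula for $\varrho$ in terms of $\psi$ and $\K\mu$. By elliptic regularity, a bound $\OO(1)$ in $H\times V$ therefore implies a bound $\OO(1)$ in each fixed $\Y^m$.

\emph{The second harmonic.} The function $Y_j$ is a highest weight vector for rotations about $\mb e_3\times\mb v_j$. For any $j,j'$, choose an axis that makes the angle $\pi/3$ with both $\mb e_3\times\mb v_j$ and $\mb e_3\times\mb v_{j'}$. With respect to this axis, the component of $Y_j$ of weight $m$ carries the fraction
\[
\binom{2l}{l+m}\Big(\frac34\Big)^{l+m}\Big(\frac14\Big)^{l-m}
\]
of $\|Y_j\|_{L^2}^2$; this is Wigner's formula for a rotated highest weight vector. The same holds for $Y_{j'}$. By Hoeffding's inequality, the weights $m<l/4$ carry a fraction at most $e^{-l/16}$. Weights add under $\Q$, and a function of weight at least $l/2$ contains only degrees at least $l/2$. So the part of $\Q(E,E)$ of degree less than $l/2$ is $\OO(e^{-l/32})$, and we discard it. In the degrees from $l/2$ to $2l$, Lemma \ref{modes} shows that each eigenvalue of $\B_0\A_0$ is at most $2\omega^2+O(1)$ or at least $c_0l^2$. Hence $\B_0\A_0-4\omega^2$ has a bounded inverse there, which gives $E_2$.

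\emph{The mean.} The equation for $E_0$ has the form $\A_0\psi=-f_1$, $\B_0\mu=f_2$ modulo constants. Expand $\Ms(U)=\Ms(0)+\Ms_1U+\Ms_2(U,U)+\cdots$. The quadratic terms of the identity $D\Ms(U)F(U)=0$ give
\[
2\langle f_1,1\rangle=\Ms_1\Q(E,\bar E)=-\Ms_2(E,\LL\bar E)-\Ms_2(\LL E,\bar E)=0.
\]
So we can solve for $\psi$. By coercivity we can solve for $\mu$ with any prescribed value of $\langle\mu,1\rangle$, and we choose $-\frac12\Ms_2(E,\bar E)$.

In both cases $\B_0\mu\in V$, which is the condition $\tr E_j=0$. By our choice of $\langle\mu,1\rangle$, the time average of the periodic function $\Ms(U_a)-\Ms(0)$ is $\OO(\eps^3)$. Its derivative $D\Ms(U_a)(\partial_tU_a-F(U_a))$ is also $\OO(\eps^3)$.
\end{proof}

\subsection{Almost conservation of the wave action}

Let $\HH^s=[H,V]_s$. Fix a radial density $\mu_*\in C_c^\infty(B_R)$ of mass one, and normalise $\psi$ by $\langle\mu_*,\psi\rangle=0$ in the transported variables. Define
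\[
|w|_s=\|\psi\|_{\HH^s}+\|\mu\|_{(\HH^{1-s})^*},\qquad\tfrac12\le s\le1.
\]
Thus $|w|_1$ is the energy norm, and we call $|w|_{1/2}$ the action norm. We compute these norms on $\Omega(t)$. By \eqref{flow} below they are uniformly equivalent to the transported ones whenever we use both.

\begin{lemma}\label{interp}
There is an absolute integer $k_0$ such that the following holds. Let $U$ be a $C^{k_0}$ solution satisfying \eqref{bound} on a time interval on which $\|U\|_{20}$ is small.
\begin{enumerate}
\item We have $\|U\|_{k_0-1}\lesssim1$. If $\tr W=0$ and $\|W\|_{k_0-1}\lesssim1$, then $\|W\|_{20}\lesssim|w|_{1/2}^{0.999}$.
\item If $U(0)$ is $\G$-invariant, then so is $U(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
i. The surface is the level set $h=0$, on which $\partial_rh\le-g/2$. So \eqref{bound} controls $\zeta$ in $C^{k_0}$, and hence $U$ in $\Y^{k_0-1}$. The functions $\varrho$ and $\psi$ are then $\OO(1)$ in $H^{k_0-2}(\Omega)$, and $O(|w|_{1/2})$ in $H^{-1}(\Omega)$. If $k_0$ is large, interpolation bounds them in $H^{22}(\Omega)$ by $\OO(|w|_{1/2}^{0.999})$. We recover $\xi$ from \eqref{constraint}, and then $W$ from $w$.

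ii. Let $\tilde U$ be the image of $U$ under an element of $\G$, and let $\mathcal E=\A[\psi]+\B^{\loc}[\mu]$ for $W=\tilde U-U$. By \eqref{AB}, the boundedness of $\K:H\to V$ and i.,
\[
\dot{\mathcal E}\le C\mathcal E+C\mathcal E^{1/2}\|W\|_{20}^2\le C'\mathcal E
\]
for some finite $C,C'$. As $\mathcal E(0)=0$, we get $W=0$.
\end{proof}

Now let $U$ be a $\G$-invariant $C^{k_0}$ solution on $[0,T']\subset[0,T]$ with
\begin{equation}\label{close}
\|U-U_a\|_{20}\le\eps^{1.99}.
\end{equation}
Since $\partial_t^jU=F_j(U)=\LL^jU+O(\|U\|^2)$, we have
\begin{equation}\label{expand}
(\zeta,\ h-\bar h,\ \phi)=\eps\Re\big(e^{-i\omega t}(Y,\hh_E,\psi_E)\big)+\OO(\eps^{1.99}),
\end{equation}
together with all space-time derivatives of order at most $8$. Here the radial profiles have been extended smoothly past $r=R$.

\begin{proposition}[Action estimate]\label{action}
Let $U$ satisfy \eqref{close}. Let $\tilde U$ be an even curve with $\tr\tilde U=0$ such that $W=\tilde U-U$ obeys $\|W\|_{20}\le\eps$. Put
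\[
\rr=\sup_{[0,T']}\Big(\|\partial_t\tilde U-F(\tilde U)\|_{19}+|\Ms(\tilde U)-\Ms(U)|+\|W\|_{20}^2\Big).
\]
Then
\[
\sup_{[0,T']}|w|_{1/2}\lesssim|w(0)|_{1/2}+\eps^{-1}\rr+\eps^K.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the coefficients.} Let $\bs\theta=\Re(i\omega^{-1}e^{-i\omega t}\grad\psi_E)$, and write $\bs\eta=\tilde{\bs\eta}+\eps\bs\theta(t,\tilde{\bs\eta})$. By \eqref{expand}, $\tilde{\bs\eta}$ follows a vector field that is $\OO(\eps^{1.99})$ in $C^4$. Hence
\begin{equation}\label{flow}
\|\bs\eta-\mathrm{id}\|_{C^3}\lesssim\eps^{0.99}\qquad\text{on }[0,T'].
\end{equation}
It follows that
\begin{equation}\label{coef}
(\A,\B)=(\A_0,\B_0)+\OO(\eps^{0.99}),\qquad(\dot\A,\dot\B)=\eps\Re\big(e^{-i\omega t}(\A_1,\B_1)\big)+\OO(\eps^{1.99}).
\end{equation}
The pair $(\A_1,\B_1)=\OO(1)$ depends on $Y$ linearly and equivariantly under rotations. The bounds hold for $\A$ as a form on $V/\R$, for the two multipliers in $\B^{\loc}$ in $C^1$, and for $\K$ as a map $V^*\to V$. For the last statement, extend $\bs\eta$ to $\R^3$. Then $-\K/4\pi$ is the inverse of the transported Dirichlet form, which depends smoothly on $\grad\bs\eta\in L^\infty$.

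We have $\langle\mu,1\rangle=D\Ms(U)W=O(\rr)$, and $\B(t)\mu_*$ is bounded in $V$. Replacing $\mu$ by $\mu-\langle\mu,1\rangle\mu_*$, we may assume that $\langle\mu,1\rangle=0$ and that \eqref{AB} holds with $\|f_1\|_H+\|f_2\|_V=O(\rr)$. From now on all functions are even and taken modulo constants, and all measures are even and of zero mass.

\emph{Step 2: the action.} Let $\RR=(\B_0\A_0)^{1/2}$. Let $X^s$, $s\in\R$, be its Hilbert scale, with norm $\|\cdot\|_{X^s}$. For $0\le s\le1$ this is the even part of $\HH^s/\R$, and the operator $\B(t)\A(t)$ defines the same spaces with uniformly equivalent norms. Consider the geometric mean \cite{PW} of $\B^{-1}$ and $\A$,
\[
G(t)=\B^{-1}(\B\A)^{1/2}=\frac2\pi\int_0^\infty(\B+s^2\A^{-1})^{-1}\dd s.
\]
It is symmetric, satisfies $G\B G=\A$, and is an isomorphism $X^s\to(X^{1-s})^*$ for $0\le s\le1$, uniformly in $t$. By \eqref{coef}, the form $\B+s^2\A^{-1}$ is a relatively small perturbation of its value at the star, uniformly in $s$. Expanding its inverse in a Neumann series and integrating in $s$, we find, as forms on $X^{1/2}$,
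\begin{equation}\label{Gdot}
G=G_0+\OO(\eps^{0.99}),\qquad\dot G=\eps\Re(e^{-i\omega t}\Gamma)+\OO(\eps^{1.99}).
\end{equation}
Here $\Gamma=\OO(1)$ is linear and equivariant in $Y$. Put
\[
\Psi=\psi+iG^{-1}\mu,\qquad\mathcal N=G[\psi]+G^{-1}[\mu].
\]
Then $\mathcal N$ is comparable to $|w|_{1/2}^2$. Using \eqref{AB} and $G\B G=\A$, we obtain
\begin{gather}
\dot{\mathcal N}=\dot G[\psi]-\dot G[G^{-1}\mu]+O(\rr|w|_{1/2})=\Re\dot G(\Psi,\Psi)+O(\rr|w|_{1/2}),\label{Ndot}\\
\dot\Psi=i\B G\Psi-iG^{-1}\dot G\Im\Psi+f_2+iG^{-1}f_1.\label{Psidot}
\end{gather}
Forms are extended to complex arguments bilinearly.

\emph{Step 3: freezing the generator.} Let $\vartheta=1/(100K)$. We claim that
\begin{equation}\label{freeze}
\|\dot\Psi-i\RR\Psi\|_{X^{-1/2+\vartheta}}\lesssim\eps^{0.9}|w|_{1/2+\vartheta}+\rr.
\end{equation}
In view of \eqref{Psidot}, it suffices to estimate $\B G-\RR=(\B-\B_0)G+\B_0(G-G_0)$. Note that $\B_0:(X^s)^*\to X^{-s}$ is an isometry. Interpolating \eqref{Gdot} with the uniform bound $X^1\to(X^0)^*$ shows that $G-G_0$ has norm $\OO(\eps^{0.9})$ from $X^{1/2+\vartheta}$ to $(X^{1/2-\vartheta})^*$. This handles the second term.

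For the first term, let $s=1/2-\vartheta$. By duality it suffices to show that $(\B-\B_0)\B_0^{-1}$ has norm $\OO(\eps^{0.99})$ on $X^s$. Multiplication by a pair of $C^1$ functions is bounded on $\HH^s$. This is clear when the second function is the trace of the first, so it remains to consider $(\psi_1,\psi_2)\mapsto(\psi_1,0)$. That map is bounded because $H^s(B_R)=[L^2,H^1_0]_s$ for $s<1/2$ \cite[Chapter 1, \S11]{LM}. Since $\K$ maps $H$ to $V$, the identity $\mu=(\B_0^{\loc})^{-1}(\B_0\mu-\K_0\mu)$ now shows that $\B_0^{-1}$ is bounded from $X^s$ to $\HH^s$. By \eqref{coef}, $\B-\B_0$ has norm $\OO(\eps^{0.99})$ on $\HH^s$. This proves \eqref{freeze}.

\emph{Step 4: a normal form.} Let $\psi_\nu$ be a real eigenbasis of $\RR$, with frequencies $\varpi_\nu$ and degrees $l_\nu$. Put $\Gamma_-=\Gamma$ and $\Gamma_+=\bar\Gamma$. By equivariance, $\Gamma_\pm(\psi_\nu,\psi_{\nu'})=0$ unless $l_\nu+l_{\nu'}\ge l$, and in that case $\varpi_\nu+\varpi_{\nu'}\pm\omega\ge c_0$ by Lemma \ref{modes}. So we may define symmetric forms by
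\[
\Xi_\pm(\psi_\nu,\psi_{\nu'})=\frac{\Gamma_\pm(\psi_\nu,\psi_{\nu'})}{i(\varpi_\nu+\varpi_{\nu'}\pm\omega)},
\]
with the value $0$ when the numerator vanishes. Suppose $\varpi_\nu\sim2^m$ and $\varpi_{\nu'}\sim2^{m'}$. On the range of denominators that occur, $1/x$ agrees with the Fourier transform of a function of $L^1$ norm $\OO(2^{-\max(m,m')})$. Since $e^{is\RR}$ is unitary on $X^{1/2}$, the form $\Xi_\pm$ has norm $\OO(2^{-\max(m,m')})$ on this pair of dyadic blocks of $X^{1/2}$. Summing over $m$ and $m'$ gives
\[
|\Xi_\pm(\Psi_1,\Psi_2)|\lesssim\|\Psi_1\|_{X^{-1/2+\vartheta}}\|\Psi_2\|_{X^{1/2}}.
\]
Let $\mathcal C=\frac\eps2\Re\sum_\pm e^{\pm i\omega t}\Xi_\pm(\Psi,\Psi)$, so that $|\mathcal C|\lesssim\eps|w|_{1/2}^2$. If $\dot\Psi$ is replaced by $i\RR\Psi$ in $\dot{\mathcal C}$, the result is exactly the term of order $\eps$ in \eqref{Ndot}. Therefore \eqref{Gdot} and \eqref{freeze} give
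\[
\Big|\frac{\mathrm d}{\mathrm dt}(\mathcal N-\mathcal C)\Big|\lesssim\eps^{1.9}|w|_{1/2+\vartheta}^2+\rr|w|_{1/2}.
\]
Let $n_*=\sup|w|_{1/2}$. Since $|w|_1\le1$, interpolation and integration in time yield
\[
n_*^2\lesssim|w(0)|_{1/2}^2+\eps^{0.9}n_*^{2-4\vartheta}+\eps^{-1}\rr\,n_*.
\]
If $n_*\ge\eps^K$, then $n_*^{-4\vartheta}\le\eps^{-0.04}$ and the middle term can be absorbed.
\end{proof}

\subsection{The resonant ray}

In this subsection and the next, $U$ is a $\G$-invariant solution satisfying \eqref{close} on all of $[0,T]$. Extend $h$ and $\phi$ to a fixed neighbourhood of $\overline{B_R}$, keeping the symmetry and \eqref{expand}. By the threefold symmetry, an invariant function $f$ has an expansion $f(0,x_3)+\frac12f_\perp(x_3)|x'|^2+O(|x'|^3)$ near the axis. Put $v=\partial_3\phi$. Near the north pole the surface is
\[
x_3=b(t)-\tfrac12\kk(t)|x'|^2+O(|x'|^3),\qquad\dot b=v(t,0,b).
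\]

We follow a sound ray up the axis. Its position is $Z$, its wave number is $\Lambda$, and $(Q,P)$ is a complex transverse Jacobi field. With coefficients evaluated at $(t,0,Z)$, they solve
\begin{equation}\label{ray}
\begin{aligned}
\dot Z&=v+c,&\dot\Lambda&=-\Lambda\,\partial_3(v+c),\\
\dot Q&=\phi_\perp Q+cP/\Lambda,\qquad&\dot P&=-\phi_\perp P-\Lambda(\partial_3\phi_\perp+c_\perp)Q.
\end{aligned}
\end{equation}
We start from $Z(0)\in[R/4,R/2]$ and $(\Lambda,Q,P)(0)=(1,1,i)$. At the times $t_1<t_2<\cdots$ at which $Z$ reaches $b$, we reflect the ray and apply the symmetry $\mb x\mapsto-\mb x$, so that it restarts from the bottom:
\begin{equation}\label{jump}
Z^+=-b,\qquad\Lambda^+=\Lambda^-,\qquad Q^+=Q^-,\qquad P^+=P^--2\kk\Lambda Q.
\end{equation}
Both \eqref{ray} and \eqref{jump} preserve $\Im(P\bar Q)=1$.

\begin{proposition}[Blue shift and focusing]\label{rayprop}
One can choose $Z(0)$ so that $\Lambda\ge c_0$ on $[0,T]$, $\Lambda\ge e^{c_0\sqrt l}$ on $[T/2,T]$, and
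\[
\Lambda^{1/2}|Q|+\Lambda^{-1/2}|P|\le\eps^{-1}\qquad\text{on }[0,T].
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the return map.} A ray that leaves the bottom at time $t$ reaches the top at a time $\mathcal T(t)$. Let $c_E=(\gamma-1)\hh_E/(2\bar c)$ and $s(x_3)=\int_{-R}^{x_3}\bar c^{-1}$. By \eqref{expand} we have, in $C^1$,
\begin{gather*}
\mathcal T(t)=t+\tau+\eps\Re(e^{-i\omega t}\Theta)+\OO(\eps^{1.99}),\\
\Theta=\frac{1+e^{-i\omega\tau}}{\sqrt\gamma}-\int_{-R}^Re^{-i\omega s(x_3)}\,\frac{\partial_3\psi_E+c_E}{\bar c^2}\dd x_3.
\end{gather*}
The first term of $\Theta$ comes from the displacement of the two poles. Integrating by parts in the term with $\partial_3\psi_E$, and using Lemma \ref{modes}.iii and \eqref{res}, we get $\Theta=2/\sqrt\gamma+O(l^{-1/2})$.

By \eqref{ray}, the distance between neighbouring rays on the axis is proportional to $1/\Lambda$. At both poles the speed of the ray relative to the surface is exactly $\sqrt\gamma$. With $\Lambda_n=\Lambda(t_n)$, it follows that $\Lambda_n/\Lambda_{n+1}=\mathcal T'(t_n)$.

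\emph{Step 2: phase locking.} By \eqref{res} there is $\alpha_*\in(\pi/2,\pi)$ with
\[
\omega\tau-2\pi n_0=-\eps\omega|\Theta|\cos\alpha_*,\qquad-0.8<\cos\alpha_*<-0.2.
\]
The phases $\alpha_n=\omega t_n-\arg\Theta$, taken modulo $2\pi$, satisfy
\[
\alpha_{n+1}=\alpha_n+\eps\omega|\Theta|(\cos\alpha_n-\cos\alpha_*)+\OO(\eps^{1.99}).
\]
As $Z(0)$ varies, $t_1$ covers an interval of length at least $c_0>2\pi/\omega$, so we can arrange that $\alpha_1=\alpha_*$. Since $\sin\alpha_*>0.6$, the recursion without its error term contracts by a factor $1-c_0\eps\omega$ near $\alpha_*$. By induction,
\begin{equation}\label{lock}
\alpha_n=\alpha_*+\OO(\eps^{0.99}),\qquad\frac{\Lambda_{n+1}}{\Lambda_n}=1+\eps\omega|\Theta|\sin\alpha_*+\OO(\eps^{1.99}).
\end{equation}
Each pass lasts $\tau+\OO(\eps)$, and during a pass $\Lambda$ changes by a bounded factor. This proves the bounds on $\Lambda$.

\emph{Step 3: the transverse map.} Let $J=ZP-\Lambda Q$, the linearised angular momentum. Let $S_n$ be the real matrix that takes $(Q,J/\Lambda)$ from time $t_n^+$ to time $t_{n+1}^+$. From \eqref{ray} and \eqref{jump},
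\begin{align}
\dot J&=-P(Z\phi_\perp-v)-\Lambda Q\big(\partial_3(x_3\phi_\perp-v)+Zc_\perp-\partial_3c\big),\label{Jdot}\\
J^+&=-J^-+2(\kk b-1)\Lambda Q.\label{Jjump}
\end{align}
For the star itself, $J$ is constant during a pass and changes sign at a reflection. Moreover $\Lambda=\Lambda_n\sqrt\gamma/\bar c$ and $x_3\,\mathrm dQ/\mathrm dx_3-Q=J/\Lambda$. The solution with $J=0$ is $(Q,P)=(Z,\Lambda)$. The solution starting from $(Q,J/\Lambda)=(0,1)$ is
\[
Q=-\frac{\bar c}{\sqrt\gamma}+x_3\Big(\frac1{\sqrt\gamma}\int_{-R}^{x_3}\frac{\bar c'(|y|)}{|y|}\dd y-\frac1R\Big).
\]
Since $\bar c'\le0$, its final value is $-D$ for some $D\ge2$.

We now compute the first order change of $J$ for the solution starting from $(Q,P)=(Z,\Lambda)$. Put $j=l(l+1)/2$. On the axis, $x_3^2f_\perp-x_3\partial_3f$ vanishes for radial $f$, and equals $-jf$ when $f$ is a radial function times $Y$. Inserting \eqref{expand} and $(Q,P)=(Z,\Lambda)(1+\OO(\eps))+\OO(\eps\Lambda^0,\eps\Lambda)$ in \eqref{Jdot}, the terms containing $\psi_E/x_3$ cancel and leave
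\[
\dot J=j\Lambda\eps\Re\big(e^{-i\omega t}(\partial_3\psi_E+c_E)\big)+\OO(\eps^{1.99}\Lambda).
\]
At the pole, $\kk b-1=j\eps\cos(\omega t)/R+\OO(\eps^{1.99})$. Since $e^{-i\omega\tau}=1+\OO(\eps)$, \eqref{Jjump} gives
\[
J(t_{n+1}^+)=j\sqrt\gamma\,\Lambda_n\,\eps\Re(e^{-i\omega t_n}\Theta)+\OO(\eps^{1.99}\Lambda_n).
\]
This solution starts from $Q=-b$, so
\begin{equation}\label{Sn}
-S_n=\begin{pmatrix}1+\OO(\eps)&D+\OO(\eps)\\[1mm] j\sqrt\gamma R^{-1}\eps|\Theta|\cos\alpha_n+\OO(\eps^{1.99})&1+\OO(\eps)\end{pmatrix}.
\end{equation}

\emph{Step 4: focusing.} By \eqref{expand}, each entry of $S_n$ is a constant, plus $\eps$ times a linear combination of $\cos\alpha_n$ and $\sin\alpha_n$ with fixed coefficients $\OO(1)$, plus $\OO(\eps^{1.99})$. By \eqref{lock}, $S_n=S_1+\OO(\eps^{1.99})$. Since $\cos\alpha_*<-0.2$, \eqref{Sn} shows that the discriminant of the characteristic polynomial of $S_1$ is less than $-\eps$. Hence $S_1/\sqrt{\det S_1}$ is conjugate to a rotation, by a matrix with condition number $O(\eps^{-1/2})$. In the corresponding norm, each $S_n/\sqrt{\det S_n}$ has norm $1+\OO(\eps^{1.49})$. There are $O(1/\eps)$ passes, so the products of these matrices are $O(\eps^{-1/2})$ in the usual norm. Finally, the evolution of $(Q,P)$ preserves area, so
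\[
\det S_n=\frac{b(t_{n+1})\Lambda_n}{b(t_n)\Lambda_{n+1}}.
\]
Thus $|Q|+|P|/\Lambda=O(\eps^{-1/2}\Lambda^{-1/2})$ at the times $t_n^+$, and therefore at all times.
\end{proof}

\subsection{The sound pulse}

We construct a Gaussian beam \cite{Ral} along the ray, with the parabolic scaling of \cite{Smith}, for the acoustic operator
\[
\W z=\rho D_t(c^{-2}D_tz)-\grad\cdot(\rho\grad z).
\]
Fix $T_*\in[T/2,T]$ with $Z(T_*)=0$, and let $f(s)=(s+i)^{-20}$. From now on $C_1$ denotes absolute constants, which may change from line to line.

\begin{proposition}[Beam]\label{beam}
For each $\lambda\ge1$ there is an even complex $C^2$ function $z$ on $\Omega(t)$, $0\le t\le T_*$, which vanishes on $\partial\Omega(t)$ and satisfies
\begin{gather}
\int_0^{T_*}\Big(\|\W z\|_{L^{3/2}(\Omega)}+\|\partial_{\mb n}z\|_{L^{8/5}(\partial\Omega)}+\|D_tz\|_{L^{6/5}(\Omega)}\Big)\dd t\le\eps^{-C_1}\lambda^{-1/8},\label{b1}\\
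\|z(t)\|_{L^1}+\|D_tz(t)\|_{L^1}\le\eps^{-C_1}(\lambda\Lambda(t))^{-1/2}.\label{b2}
\end{gather}
Moreover, there is a real $\G$-invariant function $\psi_{\mathrm s}\in C_c^\infty(\R^3)$ such that, for $\lambda\ge\eps^{-C_1}$, it is supported in $B_{2R/3}$ and
\begin{equation}\label{b3}
\|\psi_{\mathrm s}\|_{H^m}=O(\lambda^{m-1/2})\quad(0\le m\le3k+1),\qquad\Big|\int_{\Omega(0)}\rho c^{-2}\psi_{\mathrm s}D_tz(0)\Big|\ge c_0.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: one pass.} Let $t_0=0$. Continue the solution of \eqref{ray} on $[t_n,t_{n+1}]$ for a short fixed time past each reflection, without applying \eqref{jump}. Put
\[
\Pi=\frac PQ,\qquad\sigma_n=\Lambda(x_3-Z)+\tfrac12\Pi|x'|^2,\qquad A=\frac1Q\sqrt{\frac{\lambda c}\rho}\bigg|_{(t,0,Z)},\qquad z_n=Af(\lambda\sigma_n).
\]
Let $\hbar=(\lambda\Lambda)^{-1}$ and $d=|x_3-Z|+|x'|^2$. We have $\Im\Pi=|Q|^{-2}$ and $|P||Q|\ge1$. So Proposition \ref{rayprop} gives
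\[
\Im\Pi\ge\eps^{C_1}\Lambda,\qquad|\Pi|\le\eps^{-C_1}\Lambda,\qquad|A|\le\eps^{-C_1}\hbar^{-1/2},\qquad|\lambda\sigma_n+i|\ge\eps^{C_1}(1+d/\hbar).
\]
Time derivatives of $\Lambda,\Pi,A$ cost at most factors $\eps^{-C_1}$. Hence $|z_n|\le\eps^{-C_1}\hbar^{-1/2}(1+d/\hbar)^{-20}$, and each derivative of $z_n$ costs at most $\eps^{-C_1}\hbar^{-1}$. We have
\[
\W z_n=\lambda^2A\rho\big(c^{-2}(D_t\sigma_n)^2-\grad\sigma_n\cdot\grad\sigma_n\big)f''+\lambda\big(2\rho c^{-2}\dot AD_t\sigma_n+A\W\sigma_n\big)f'+f\,\W A.
\]
By \eqref{ray}, $\dot\Pi+2\phi_\perp\Pi+c\Pi^2/\Lambda+\Lambda(\partial_3\phi_\perp+c_\perp)=0$. Taylor expansion at the ray then gives
\[
D_t\sigma_n=-c(t,\mb x)\Lambda\Big(1+\frac{\Pi^2|x'|^2}{2\Lambda^2}\Big)+O(\eps^{-C_1}\Lambda d^{3/2}).
\]
The remainder may be differentiated, each derivative lowering the power of $d$ by at most one. So the bracket multiplying $f''$ is $O(\eps^{-C_1}\Lambda^2d^{3/2})$. On the ray,
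\[
D_t\sigma_n=-c\Lambda,\qquad\W\sigma_n=-\rho D_t(\Lambda/c)-\Lambda\partial_3\rho-2\rho\Pi.
\]
The bracket multiplying $f'$ therefore vanishes there if
\[
\frac{2\dot A}A=\partial_3(v+c)+\frac{D_tc}c-\frac{c\,\partial_3\rho}\rho-\frac{2c\Pi}\Lambda.
\]
By the continuity equation $D_t\rho=-\rho(\partial_3v+2\phi_\perp)$, the right-hand side is the logarithmic derivative of $c/(\rho Q^2)$ along the ray, as required. When the continued ray lies outside $\Omega(t)$, the continuity equation holds on it up to an error $O(d)$, for every $\mb x\in\Omega(t)$. In all cases the second bracket is $O(\eps^{-C_1}|A|\Lambda d^{1/2})$, and we conclude that
\[
|\W z_n|\le\eps^{-C_1}\hbar^{-1}(1+d/\hbar)^{-15}\qquad\text{in }\Omega(t).
\]
The set $\{d\le\hbar\}$ has volume $O(\hbar^2)$. Up to factors $\eps^{-C_1}$, this gives
\[
\|\W z_n\|_{L^{3/2}}\le\hbar^{1/3},\qquad\|D_tz_n\|_{L^{6/5}}\le\hbar^{1/6},\qquad\|z_n\|_{L^1}+\|D_tz_n\|_{L^1}\le\hbar^{1/2}.
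\]

\emph{Step 2: reflections.} Let $\chi_n(t)$ equal $1$ on a fixed neighbourhood of $[t_n,t_{n+1}]$ and vanish outside a slightly larger one. Put
\[
z^\flat=\sum_n(-1)^n\chi_n(t)\big(z_n(t,\mb x)+z_n(t,-\mb x)\big).
\]
Where $\chi_n'\ne0$ we have $d\ge c_0$ on $\Omega(t)$, so the cut-off errors are $O(\eps^{-C_1}\hbar^{10})$. The same bound holds for the boundary values of $z^\flat$ and its first two derivatives, except near the poles at times near some $t_{n+1}$.

By symmetry, consider the north pole. There the only terms of $z^\flat$ that are not negligible are $\pm(z_n(t,\mb x)-z_{n+1}(t,-\mb x))$. On the surface, $d$ is comparable for both to $d_\partial=|t-t_{n+1}|+|x'|^2$. By \eqref{jump} and $\dot b=v$, the phases $\sigma_n(t,\mb x)$ and $\sigma_{n+1}(t,-\mb x)$ are both equal on the surface to
\[
-\sqrt\gamma\,\Lambda_{n+1}(t-t_{n+1})+\tfrac12\big(\Pi(t_{n+1}^-)-\kk\Lambda_{n+1}\big)|x'|^2+O(\eps^{-C_1}\Lambda d_\partial^{3/2}).
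\]
The two amplitudes agree up to a relative error $O(\eps^{-C_1}d_\partial)$. The difference therefore gains a factor $\hbar^{1/2}$. To see this, use the mean value theorem where $d_\partial$ is smaller than a suitable power of $\eps$, and the decay of $f$ elsewhere. Thus the boundary value $z^\partial$ of $z^\flat$ satisfies
\[
|\partial^mz^\partial|\le\eps^{-C_1}\hbar^{-m}(1+d_\partial/\hbar)^{-15},\qquad m\le2,
\]
for derivatives along the moving surface.

Extend $z^\partial$ radially in the coordinates $\mb y=X^{-1}(\mb x)$, and multiply by a cut-off in $(R-|\mb y|)/\tilde\hbar(t)$. Here $\tilde\hbar$ is smooth and comparable to $\hbar$, with first two derivatives $O(\hbar)$. Let $z$ be $z^\flat$ minus this extension. Then $z$ is even and vanishes on $\partial\Omega(t)$.

Up to factors $\eps^{-C_1}$, the correction adds to $\W z$ a term of size $\hbar^{-2}$, concentrated in a volume $\hbar^2$ during a time $\hbar$. Its norm in $L^1_tL^{3/2}$ is $\hbar^{1/3}$ per reflection. Its contribution to the norms of $z$ and $D_tz$ is smaller than that of $z^\flat$. Finally, $\partial_{\mb n}z$ has size $\hbar^{-3/2}$ and is concentrated on an area $\hbar$ during a time $\hbar$, so its norm in $L^1_tL^{8/5}(\partial\Omega)$ is $\hbar^{1/8}$ per reflection. Since $\hbar=O(1/\lambda)$ and there are $O(1/\eps)$ passes, \eqref{b1} and \eqref{b2} follow.

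\emph{Step 3: the seed.} Choose a real $\chi\in C_c^\infty(\R^2)$ with
\[
\int_{\R\times\R^2}\chi(s,|y'|^2)f'\big(s+\tfrac i2|y'|^2\big)\dd s\dd y'\ne0,
\]
and put $\psi_{\mathrm s}=\lambda^{1/2}\chi\big(\lambda(|x_3|-Z(0)),\lambda|x'|^2\big)$. The Sobolev bounds follow by scaling. On the upper half of the support,
\[
D_tz(0)=-c\lambda A\,f'\big(\lambda(x_3-Z(0))+\tfrac i2\lambda|x'|^2\big)+O(\eps^{-C_1}\lambda),
\]
where $|A|$ is comparable to $\lambda^{1/2}$. The lower half contributes equally, and the support has volume comparable to $\lambda^{-2}$. This gives \eqref{b3}.
\end{proof}

\subsection{Conclusion of the proof}

The map $\D$ used below collects the compatibility conditions and the mass constraint; see Lemma \ref{compat}.

\begin{proof}[Proof of Theorem \ref{main}]
Note that $\eps_0^{-1-\delta}=T$.

\emph{Step 1: the pump persists.} Since $\tr\LL^jE=0$ for all $j$ and $E$ has zero linearised mass, $\D(U_a(0))=\OO(\eps^2)$. Lemma \ref{compat}.i gives $\G$-invariant data $U_0$, admissible of order $k$ and with the mass of the star, such that $\|U_0-U_a(0)\|_{3k}\lesssim\eps^2$.

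Let $U$ be a $C^{k_0}$ solution with data $U_0$ that satisfies \eqref{bound} on $[0,T']\subset[0,T]$. As long as \eqref{close} holds, $U$ is $\G$-invariant by Lemma \ref{interp}. Proposition \ref{action} applies with $\tilde U=U_a$ and $\rr\lesssim\eps^3$, and gives $|w|_{1/2}\lesssim\eps^2$. By Lemma \ref{interp}, $\|U-U_a\|_{20}\lesssim\eps^{1.998}$, which is strictly better than \eqref{close}. By continuity, \eqref{close} holds on $[0,T']$.

So $U_0$ has property ii. If it also has property i., we are done. Otherwise there is such a solution $U$ on all of $[0,T]$, and Propositions \ref{rayprop} and \ref{beam} apply to it.

\emph{Step 2: adding the seed.} Let $\lambda=\eps^{-C_2}$, where $C_2$ is an absolute constant much larger than all the constants $C_1$. Put
\[
\beta=\lambda^{-3000k}=\eps^K,
\]
which fixes $K$. Let $W_{\mathrm s}=(0,0,\psi_{\mathrm s}\circ X(0))$. By Taylor's formula, Lemma \ref{compat}.ii and \eqref{b3},
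\[
\|\D(U_0+\beta W_{\mathrm s})\|=O\big(\beta\lambda^{-1/2}+\beta^2\lambda^{6k+1}\big)=O(\beta\lambda^{-1/2}).
\]
Lemma \ref{compat}.i gives $\G$-invariant data $\tilde U_0$, admissible of order $k$ and with the mass of the star, such that
\begin{equation}\label{seed}
\|\tilde U_0-U_0-\beta W_{\mathrm s}\|_{3k}=O(\beta\lambda^{-1/2}).
\end{equation}
We have $\|\tilde U_0\|_{3k}\lesssim\eps$, and we show that $\tilde U_0$ has properties i.\ and ii.

Let $\tilde U$ be a $C^{k_0}$ solution with data $\tilde U_0$ that satisfies \eqref{bound} on $[0,T']\subset[0,T]$, and let $W=\tilde U-U$. By \eqref{b3} and \eqref{seed}, $|w(0)|_{1/2}=O(\beta)$ and $\|W(0)\|_{20}\le\frac12\beta^{0.99}$. As long as $\|W\|_{20}\le\beta^{0.99}$, the solution $\tilde U$ is $\G$-invariant and Proposition \ref{action} applies with $\rr\le\beta^{1.98}$. It gives
\begin{equation}\label{wsmall}
|w|_{1/2}\lesssim\beta.
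\end{equation}
Lemma \ref{interp} then gives $\|W\|_{20}\lesssim\beta^{0.999}$. By continuity, these bounds hold on $[0,T']$. This proves ii.

\emph{Step 3: the contradiction.} Suppose that $T'=T$. We pair $w$ with the beam by means of the symplectic form:
\[
\mathcal I(t)=\int_{\Omega(t)}\big(\varrho z+\rho c^{-2}\psi D_tz\big)\dd\mb x.
\]
In $\Omega(t)$, the system \eqref{AB} reads
\[
\partial_t\varrho+\grad\cdot(\varrho\mb u)+\grad\cdot(\rho\grad\psi)=f_1,\qquad D_t\psi+c^2\varrho/\rho+\K\mu=f_2+\upsilon(t).
\]
The normalisation of $\psi$ gives $\upsilon=\langle\mu,\B\mu_*\rangle-\langle\mu_*,f_2\rangle=O(|w|_{1/2}+\rr)$. Since $z=0$ and $\rho=1$ on the surface, integration by parts yields
\[
\dot{\mathcal I}=\int_\Omega\psi\,\W z+\int_{\partial\Omega}\psi\,\partial_{\mb n}z+\int_\Omega\big(f_1z+\rho c^{-2}(f_2+\upsilon-\K\mu)D_tz\big).
\]
The space $V$ embeds in $L^6(\Omega)\times L^4(\partial\Omega)$, so $\HH^{1/2}$ embeds in $L^3(\Omega)\times L^{8/3}(\partial\Omega)$. Also $\K$ is symmetric and maps $L^{6/5}(\Omega)$ to $V$, so $\|\K\mu\|_{L^6}=O(|w|_{1/2})$. By H\"older's inequality, \eqref{b1}, \eqref{b2} and \eqref{wsmall},
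\[
|\mathcal I(T_*)-\mathcal I(0)|\le\eps^{-C_1}\big(\beta\lambda^{-1/8}+\beta^{1.98}\big)=o(\beta)\qquad\text{as }l\to\infty.
\]

At $t=0$, \eqref{seed} shows that $(\varrho,\psi)=(0,\beta\psi_{\mathrm s})+O(\beta\lambda^{-1/2})$ in $L^\infty$, including the constant that normalises $\psi$. By \eqref{b2} and \eqref{b3}, $|\mathcal I(0)|\ge c_0\beta$. On the other hand, $\varrho$ and $\psi$ are bounded at time $T_*$, so \eqref{b2} and Proposition \ref{rayprop} give
\[
|\mathcal I(T_*)|\le\eps^{-C_1}e^{-c_0\sqrt l}=o(\beta),
\]
because $\eps$ and $\beta$ are fixed powers of $l$. This is a contradiction, so $\tilde U_0$ has property i.
\end{proof}

\appendix
\section{Appendix}

\subsection{Compatible initial data}

Define a smooth map on a neighbourhood of $0$ in $\Y^{3k}$ by
\[
\D(U)=\big(\tr F_0(U),\dots,\tr F_k(U),\ \Ms(U)-\Ms(0)\big)\in\prod_{j=0}^kH^{3k-j-1/2}(\partial B_R)\times\R.
\]

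\begin{lemma}\label{compat}
For $U$ small in $\Y^{3k}$ the following hold, with constants uniform in $\kappa\in I$.
\begin{enumerate}
\item There is $U'$ with $\D(U')=0$ and $\|U'-U\|_{3k}\le C\|\D(U)\|$. If $U$ is $\G$-invariant, $U'$ can be taken $\G$-invariant.
\item If $\varphi\in H^{3k+1}$ is supported in $B_{3R/4}$, then $\|D\D(U)(0,0,\varphi)\|\le C\|\varphi\|_{L^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
i. We show that $D\D(0)$ is onto, already on variations with $\delta\zeta=0$. The system linearised at the star is
\[
\partial_t\hh=-\bar c^2\bar\rho^{-1}\grad\cdot(\bar\rho\grad\psi),\qquad\partial_t\psi=-\hh-\K\mu,\qquad\partial_t\xi=\partial_r\psi,
\]
and the $j$-th component of $D\D(0)$ is $\partial_t^j(\hh-g\xi)$ on $\partial B_R$. Up to compact operators, this component is the trace of $(\gamma\lpc)^{j/2}\hh$ for even $j$, and of $-(\gamma\lpc)^{(j+1)/2}\psi$ for odd $j$. By the trace theorem these principal parts are jointly onto. So $D\D(0)$ has closed range.

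On a single spherical harmonic, the components of $D\D(0)$ are linear functionals of the radial profiles of $\hh$ and $\psi$. The $j$-th one contains $\partial_r^j\hh(R)$ or $\partial_r^{j+1}\psi(R)$ with a non-zero coefficient, and this derivative occurs neither in the earlier ones nor in the mass. So they are linearly independent, and the range is dense.

Thus $D\D(0)$ has a bounded right inverse, which we average over $\G$. The implicit function theorem gives $U'$. The constants are uniform because, after rescaling to the unit ball, $\D$ depends continuously on $\kappa$.

ii. The mass does not depend on $\varphi$. The vectors $W_j=DF_j(U)(0,0,\varphi)$ are the formal time derivatives for the equation $\partial_tW=DF(U(t))W$. The operator $DF(U(t))$ and its formal time derivatives are built from differential operators, boundary traces, harmonic extension and the Newtonian potential.

Fix radii $3R/4=r_0<\dots<r_k<R$. We claim that $W_j$ is the sum of two terms, both of norm at most $C\|\varphi\|_{L^2}$. The first is a pair of distributions $(\delta q,\delta\varphi)\in H^{-j}\times H^{-j}$ supported in $\overline{B_{r_j}}$. The second lies in $\Y^{3k-j}$. More precisely, we may take the first term in $H^{-j-1}\times H^{-j}$, since this is the scale on which the system loses one derivative at each step, and only the existence of some fixed negative order matters below.

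The claim follows by induction on $j$. Differential operators preserve supports, and their coefficients have at least $2k-1$ Sobolev derivatives, enough to multiply these distributions. Traces do not see the first term. The potential of the first term is smooth away from its support, so a cut-off between $r_j$ and $r_{j+1}$ splits it into two terms of the required kinds. Only the second term contributes to $\tr W_j$, which proves ii.
\end{proof}

\end{document}
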